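\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\R{\mathbb R}
\newcommand\HH{\mathbb H}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Yang--Mills connections on homology spheres]{Existence of non-minimal Yang--Mills connections on homology four-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth closed four-manifold with the integral homology of $S^4$. We prove that, unless $X$ is diffeomorphic to $S^4$, every Riemannian metric on $X$ admits an irreducible non-minimal Yang--Mills connection on the trivial $SU(2)$-bundle, with energy below that of two instantons. No symmetry, genericity or curvature condition is imposed. Consequently, the energy gap of Gursky, Kelleher and Streets characterizes the standard smooth four-sphere among homology spheres. The proof combines a mountain pass argument below the first bubbling level with a maximum principle for triples of closed self-dual forms.
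\end{abstract}

\subjclass[2020]{Primary 58E15; Secondary 53C07, 35B50, 57K40.}
\maketitle

\section{Introduction}

Our subject is the Yang--Mills problem
$$
\left\{
\begin{array}{l}
d_A^*F_A=0\quad\mbox{on } X,\\
F_A\not\equiv0,
\end{array}
\right.
\leqno{(P)}
$$
where $(X,g)$ is a closed oriented Riemannian four-manifold with $H_*(X;\mathbb Z)\cong H_*(S^4;\mathbb Z)$, and $A$ is a connection on $X\times SU(2)$. The solutions are the non-flat critical points of
$$
E(A)=-\frac1{8\pi^2}\int_X\tr(F_A\wedge *F_A)=E^+(A)+E^-(A),
$$
where $E^\pm$ are the contributions of $F_A^\pm$. An instanton of unit charge has $E=1$. On the trivial bundle $E^+=E^-$, so a solution of $(P)$ is neither self-dual nor anti-self-dual. It is also irreducible, since $X$ has no nonzero harmonic two-form.

For the round sphere, $(P)$ was solved by Sibner, Sibner and Uhlenbeck \cite{SSU}. Further non-minimal solutions were found by Sadun and Segert \cite{SS}, Bor \cite{Bor}, Parker \cite{Pa} and Wang \cite{Wang}, on $S^4$, $S^1\times S^3$ and $S^2\times S^2$. In all these works the metric has a continuous group of isometries. In the opposite direction, Gursky, Kelleher and Streets \cite{GKS} proved that every solution of $(P)$ on the round sphere has $E\ge2$; see also Dayaprema and Waldron \cite{DW}.

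Whether an arbitrary Riemannian four-manifold carries a non-minimal $SU(2)$ solution is a long-standing question. Taubes \cite{T84,T88} developed a Morse theory for $E$, but a min-max sequence may split into instantons and anti-instantons. Gluing constructions meet the obstructions studied recently by Waldron and Yin \cite{WY} and Gauvrit \cite{Ga}. On a homology sphere there are no abelian solutions, and no homologically essential curves or surfaces along which to move an instanton. We know of no previous existence result that holds for all metrics on such a manifold.

We answer the question for every homology sphere except the standard one.

\begin{theorem}\label{main}
Let $X$ be a smooth integral homology four-sphere which is not diffeomorphic to $S^4$. Then, for every smooth Riemannian metric on $X$, problem $(P)$ has a smooth irreducible solution $A$ with $0<E(A)<2$.
\end{theorem}

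There are infinitely many such manifolds, distinguished by their fundamental groups \cite{Ke}. The theorem also covers exotic four-spheres, should they exist. Together with \cite{GKS}, it gives a differentiable sphere theorem.

\begin{corollary}
A smooth integral homology four-sphere is diffeomorphic to $S^4$ if and only if it has a metric for which all solutions of $(P)$ satisfy $E\ge2$.
\end{corollary}

Thus the smooth four-dimensional Poincar\'e conjecture is equivalent to the existence of such a metric on each homotopy four-sphere. We make no claim about that conjecture, nor about the solvability of $(P)$ for all metrics on the standard $S^4$.

The proof is a dichotomy. The interaction of a small instanton at $y$ with a small anti-instanton at $x$ is a traceless quadratic form in their relative orientation $q\in SU(2)$. If this form has two negative directions for some $x$, rotating $q$ gives an essential loop below the level $2$, and hence a solution. The use of attracting pairs in a min-max argument is due to Taubes \cite{T84,T88}; see also \cite{SSU}.

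Otherwise, we show that the three closed self-dual forms describing the interaction are pointwise independent on $X\setminus\{y\}$. The theorem of Gromov and McDuff then identifies $X$. The idea of applying that theorem to self-dual harmonic forms on a punctured homotopy sphere also goes back to Taubes; see Gerig \cite{Ge}. Our main new tool is the independence result, Theorem \ref{lewy}. It is in the spirit of the theorems of Lewy \cite{Le} and Gleason and Wolff \cite{GW} on Hessians of harmonic functions.

Section 2 collects known results and some linear algebra. Section 3 establishes compactness below the level $2$, and Section 4 contains the energy estimates. The independence result is proved in Section 5, and Theorem \ref{main} in Section 6.

\section{Preliminary results}

We use Uhlenbeck's compactness and removable singularity theorems \cite{U1,U2}, standard facts from \cite{DK}, and the following four results.

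\begin{theorem}[\cite{GKS}]\label{gap}
An $SU(2)$ Yang--Mills connection over the round $S^4$ is either self-dual, or anti-self-dual, or satisfies $E\ge|c_2|+2$. In particular, if it is not flat, then $\max\{E^+,E^-\}\ge1$.
\end{theorem}

\begin{theorem}[\cite{St,We,Wa,DW}]\label{flow}
On a closed four-manifold, the flow $\partial_tA=-d_A^*F_A$ with smooth initial data has a unique smooth solution for all $t\ge0$. It depends continuously on the data in $H^k$, for $k$ large. Moreover:
\begin{itemize}
\item[$(i)$] if $r\le1$ and $|F|\le r^{-2}$ on $X\times[t-r^2,t]$, then $|\nabla^jF|\le C_jr^{-2-j}$ on $X\times[t-r^2/2,t]$;
\item[$(ii)$] if $E(A(t))$ is small enough, then $|\nabla^jF_{A(t+1)}|\le C_jE(A(t))^{1/2}$.
\end{itemize}
\end{theorem}

\begin{theorem}[\cite{Ar,Ba}]\label{nodal}
Let $\Phi\not\equiv0$ be a bundle-valued form on a connected Riemannian four-manifold, with $(d_B+d_B^*)\Phi=0$ for a metric connection $B$. Then $\Phi$ vanishes nowhere to infinite order, and its zero set has Hausdorff dimension at most $2$. In particular, $\{\Phi\ne0\}$ is connected.
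\end{theorem}

\begin{theorem}[{\cite{Gr,Mc}, \cite[Theorem 9.4.2]{MS}}]\label{gromov}
Let $U$ be a connected symplectic four-manifold with $H_2(U;\mathbb Z)=0$. Suppose that the complement of a compact set is symplectomorphic to the complement of a closed ball in the standard $\R^4$. Then there is a symplectomorphism $U\to\R^4$ which agrees with the given one outside a compact set.
\end{theorem}

We identify $SU(2)$ with the unit quaternions and its Lie algebra with $\im\HH$. With the Euclidean norm on $\im\HH$ we have $E=(4\pi^2)^{-1}\|F\|_{L^2}^2$. Let $e_0=1,e_1,e_2,e_3$ be the usual basis of $\HH$. An oriented orthonormal frame identifies a tangent space with $\HH$. The space $\Lambda^+$ then has the basis $\Omega_a=dx_0\wedge dx_a+dx_b\wedge dx_c$, where $(a,b,c)$ is a cyclic permutation of $(1,2,3)$. For $q\in\HH$, put
$$
\Omega^q=\sum_a\Omega_a\otimes qe_a\bar q,\qquad R(q)_{ab}=\ip{qe_a\bar q}{e_b}.
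$$
To $\Phi\in\Lambda^+\otimes\im\HH$ we attach a $3\times3$ matrix $L$ and a symmetric endomorphism $M$ of $\HH$ by
$$
\Phi=-\sum_{a,b}L_{ab}\,\Omega_a\otimes e_b,\qquad
\ip{Mq}{q}=\tfrac12\ip{\Phi}{\Omega^q}=-\sum_{a,b}L_{ab}R(q)_{ab}.
$$
For cyclic $(a,b,c)$ this reads
\begin{equation}\label{entries}
M_{00}=-\tr L,\quad M_{aa}=\tr L-2L_{aa},\quad M_{0c}=L_{ba}-L_{ab},\quad M_{ab}=-L_{ab}-L_{ba},
\end{equation}
so $\tr M=0$. After rotating the frame and the gauge, $L=\mathrm{diag}(s_1,s_2,s_3)$ with $s_1\ge s_2\ge|s_3|$. The eigenvalues of $M$, in increasing order, are
$$
\mu_1=-s_1-s_2-s_3,\quad \mu_2=s_2+s_3-s_1,\quad \mu_3=s_1+s_3-s_2,\quad \mu_4=s_1+s_2-s_3.
$$
We call $\Phi$ \emph{admissible} if $\mu_2\ge0$. This condition is closed, and invariant under rotations and positive scaling. For admissible $\Phi$, the number
$$
\kappa:=\mu_2+\mu_3=2s_3
$$
is nonnegative, and it is positive exactly when $L$ is invertible. In that case the orthogonal factor in the polar decomposition of $L$ is $R(q_1)$, where $q_1$ is a unit eigenvector for $\mu_1$.

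A change of frame $v\mapsto pvp'$ acts on the variable $q$ by $q\mapsto q\bar p$. Locally, therefore, $q$ is a spinor, and $\nabla$ denotes the Levi-Civita derivative. The product $(q,q',v)\mapsto\bar qq'v$, which takes two spinors and a vector to a vector, is parallel. We write $\Delta=-\nabla^*\nabla$.

\begin{lemma}\label{closed}
Let $\Phi$ be a closed self-dual $\im\HH$-valued form. Given an orthonormal basis $q_1,\dots,q_4$ of $\HH$ at a point, set
$$
v_{lk}=q_l\sum_{i=0}^3\ip{(\nabla_iM)q_k}{q_l}\,e_i .
$$
Then $\sum_{l=1}^4v_{lk}=0$ for each $k$. Moreover $\Delta L=\mathcal RL$, where the matrix $\mathcal R$ depends linearly on the curvature of $g$.
\end{lemma}

\begin{proof}
Since $\Omega_a(v,w)=\ip{e_av}{w}$, the equation $d^*\Phi=0$ says that $\sum_ae_a\nabla L_{ab}=0$ for each $b$, with gradients regarded as quaternions. Multiply on the left by $e_b$ and sum over $b$. By \eqref{entries} we obtain
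$$
\sum_i\big((\nabla_iM)q\big)e_i=0
$$
for $q=1$. Applying this to $\bar q\Phi q$, with $q$ a constant unit quaternion, gives the same identity for every $q$. Take $q=q_k$ and expand in the basis $(q_l)$. The last assertion is the Weitzenb\"ock formula.
\end{proof}

\section{A compactness result for the Yang--Mills energy}

In this section all connections are on $X\times SU(2)$, and $\Theta$ is the product connection.

\begin{lemma}\label{compact}
If $A(t)$ is a solution of the flow with $E(A(0))<2$, there is a smooth Yang--Mills connection whose energy is $\lim_{t\to\infty}E(A(t))$.
\end{lemma}

\begin{proof}
Suppose that the curvature is unbounded. Choose $x_n\in X$ and $t_n\to\infty$ with
$$
r_n^{-2}:=|F|(x_n,t_n)=\max_{X\times[0,t_n]}|F|\to\infty,
$$
and rescale parabolically by $r_n$ at $(x_n,t_n)$. By Theorem \ref{flow}$(i)$, all derivatives of the rescaled curvatures are bounded. The scale invariant integral $\int_{t_n-r_n^2}^{t_n}\|d_A^*F_A\|^2dt$ tends to zero, because the energy converges. Hence the slices at the times $t_n$ subconverge, modulo gauge, to a non-flat Yang--Mills connection on $\R^4$ with $E^\pm\le E(A(0))/2<1$. It extends to $S^4$, which contradicts Theorem \ref{gap}.

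Thus the curvature and its derivatives are bounded. Apply Uhlenbeck's compactness theorem along times $t_n\to\infty$ at which $\|d_A^*F_A\|\to0$.
\end{proof}

\begin{proposition}\label{pass}
Let $\gamma:X\to SU(2)$ be a map which is not null-homotopic. If $\Theta$ is joined to $\gamma^*\Theta$ by a piecewise smooth path in $\{E<2\}$, then $(P)$ has a solution with $E<2$.
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the Hilbert manifold of $H^k$ connections modulo the gauge transformations equal to $1$ at a fixed point. We may assume that $\gamma=1$ there. The path projects to a loop at $[\Theta]$. This loop is not contractible, because the projection to $\mathcal B$ is a principal bundle and the monodromy is $\gamma$.

Suppose that there is no solution with $E<2$, and apply the flow to the path. The end points do not move. By Lemma \ref{compact} the energy of each trajectory decreases to zero, uniformly along the path by Dini's theorem. By Theorem \ref{flow}$(ii)$ and Uhlenbeck compactness, the loop eventually lies in any prescribed neighborhood of the set of flat classes. The point $[\Theta]$ is isolated in this set, since $H^1(X;\R)=0$. So the loop is eventually contained in a contractible neighborhood of $[\Theta]$, a contradiction.
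\end{proof}

\section{Proof of some energy estimates}

Scale $g$ so that its injectivity radius exceeds $1$. In normal coordinates $x\in\HH$, put $r=|x|$, $u=\bar x/r$, and
$$
\sigma=u^{-1}du=\frac{\im(x\,d\bar x)}{r^2},\qquad
\sigma'=u\,du^{-1}=\frac{\im(\bar x\,dx)}{r^2},\qquad
\varphi_t=\frac{t^2}{r^2+t^2}.
$$
Let $\chi_t=\chi(r/t)$, where $\chi$ is smooth, nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

The gauge transformation $u^{-1}$ takes $f\sigma$ to $(1-f)\sigma'$. For the Euclidean metric, $\varphi_t\sigma$ is the anti-self-dual instanton of scale $t$, and $\varphi_t\sigma'$ is the self-dual one. The latter equals $(1-\varphi_t)\sigma$ in its regular gauge, where its curvature at $0$ is $-2t^{-2}\Omega^1$. We also have the Euclidean identities
\begin{equation}\label{model}
(\sigma\wedge\sigma)^+=r^{-2}\Omega^1,\qquad
G_0:=d(r^{-2}\sigma')=dz\wedge d\bar z=-2r^{-4}\Omega^u,\quad z=x^{-1}.
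\end{equation}
Fix $y\in X$. In the next two lemmas the coordinates are centered at $y$, and $r$ is extended to $X$ as the distance from $y$.

\begin{lemma}\label{green}
There is an $\im\HH$-valued one-form $\beta$ on $X\setminus\{y\}$, with $|\nabla^j\beta|\le C_jr^{-1-j}$, such that
$$
G:=d(\chi_1r^{-2}\sigma'+\beta)
$$
is self-dual.
\end{lemma}

\begin{proof}
The metric is Euclidean up to $O(r^2)$. Hence $f=d^-(\chi_1r^{-2}\sigma')$, computed away from $y$, satisfies $|\nabla^jf|\le C_jr^{-2-j}$. As $b_2(X)=0$, the operator $d^-d^*$ is invertible on anti-self-dual forms. Let $\beta=-d^*(d^-d^*)^{-1}f$. The kernel of this operator is $O(\mathrm{dist}^{-3})$, so $|\beta|\le C/r$. Scaled interior estimates for $d^-\beta=-f$, $d^*\beta=0$ bound the derivatives.
\end{proof}

The next lemma is Taubes' construction \cite{T82}, with the far field recorded.

\begin{lemma}\label{inst}
Let $I_\rho=\chi_{\sqrt\rho}\,\varphi_\rho\sigma'$, extended over $y$ by the regular gauge to a connection on a bundle $Q$. For small $\rho$ there is a smooth self-dual connection $B_\rho$ on $Q$, with $E(B_\rho)=1$, such that, as $\rho\to0$:
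\begin{itemize}
\item[$(i)$] $\rho^{-2}F_{B_\rho}\to G$ locally uniformly on $X\setminus\{y\}$;
\item[$(ii)$] $E\big(I_\rho+t(B_\rho-I_\rho)\big)\to1$ uniformly for $t\in[0,1]$;
\item[$(iii)$] the pull-back of $B_\rho-I_\rho$ by $x\mapsto\rho x$ tends to $0$ in $C^\infty_{\rm loc}(\HH)$, in the regular gauge.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A=\chi_1\varphi_\rho\sigma'+\rho^2(1-\chi_\rho)\beta$. Then
\begin{equation}\label{error}
|F_A|\le C\rho^{-2},\qquad |F_A^-|\le C\rho^4(r+\rho)^{-4}.
\end{equation}
Indeed, for $r\le\rho$ the metric error and the terms containing $\beta$ are bounded. For $\rho\le r\le\frac12$,
$$
F_A=\rho^2G+(F_{\varphi_\rho\sigma'}-\rho^2G_0)+O(\rho^4r^{-4}),
$$
where the bracket is $O(\rho^4r^{-6})$ and is self-dual for the Euclidean metric. For $r\ge\frac12$ we have $F_A=\rho^2G+O(\rho^4)$.

For anti-self-dual forms $\eta$ with values in $\mathrm{ad}\,Q$ we claim that
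\begin{equation}\label{coercive}
\|\eta\|_{L^4}+\|\nabla_A\eta\|_{L^2}\le C\|d_A^*\eta\|_{L^2},
\end{equation}
uniformly for small $\rho$. The Weitzenb\"ock formula for $\eta$ involves only $F_A^-$, which is bounded. With the inequalities of Kato and Sobolev, it gives \eqref{coercive} with $C\|\eta\|_{L^2}$ added on the right. If that term could not be dropped, we would find $\rho_n\to0$ and $\eta_n$ with $\|\eta_n\|_{L^2}=1$ and $d_A^*\eta_n\to0$. The $L^4$ bound prevents concentration at $y$. A subsequence would therefore converge to a nonzero coclosed anti-self-dual form on $X$, which is impossible.

Write $f=d_A^-d_A^*\eta$, $a=d_A^*\eta$ and $\|f\|_*=\|f\|_{L^2}+\rho^{-1}\|f\|_{L^{4/3}}$. By \eqref{coercive}, the map $\eta\mapsto f$ is invertible and $\|a\|_{L^2}\le C\|f\|_{L^{4/3}}$. We also have $|d_A^*a|\le C|F_A^-||\eta|$. The Weitzenb\"ock formula for $a$ and \eqref{error} now give
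$$
\|\nabla_Aa\|_{L^2}+\|a\|_{L^4}+\rho^{-1}\|a\|_{L^2}\le C\|f\|_*.
$$
Consequently $\|(a\wedge a')^-\|_*\le C\|f\|_*\|f'\|_*$, while $\|F_A^-\|_*\le C\rho^2$. The contraction principle yields a solution of
\begin{equation}\label{sd}
d_A^-d_A^*\eta+(a\wedge d_A^*\eta)^-=-F_A^-
\end{equation}
with $\|f\|_*\le C\rho^2$. Put $B_\rho=A+a$, and note that $\|\eta\|_{L^4}\le C\rho^3$.

Regard \eqref{sd} as a linear elliptic equation for $\eta$ whose first order coefficient $a$ is small in $L^4$. Interior $W^{2,p}$ estimates with $2<p<4$, followed by bootstrapping, show that $\eta$ is smooth. On compact subsets of $X\setminus\{y\}$ they give $\eta=O(\rho^3)$ in every $C^j$, which proves $(i)$. After rescaling by $\rho$ at $y$, the $L^4$ norm of $\eta$ and the local $C^j$ norms of the right side are $O(\rho^2)$, and $(iii)$ follows in the same way. Finally, $\|B_\rho-I_\rho\|_{L^4}+\|d_{I_\rho}(B_\rho-I_\rho)\|_{L^2}=O(\rho)$, which gives $(ii)$.
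\end{proof}

We now add an anti-instanton. A \emph{gluing datum} $\xi$ consists of a point of $X$, an oriented orthonormal frame there, and an element of the fiber of $Q$, taken up to sign. For a connection $B$ on $Q$, it determines normal coordinates and a radial gauge. In these, and for $\lambda/\rho$ small, set
$$
B\#(\xi,\lambda)=(1-\chi_{\lambda^2/\rho})B+\chi_\rho\varphi_\lambda\sigma .
$$
This equals $B$ for $r\ge\rho$ and $\varphi_\lambda\sigma$ near the center. The gauge transformation $u^{-1}$ extends it smoothly over the center. The resulting bundle has $c_2=0$, so it is trivial. The construction is smooth in $(B,\xi,\lambda)$. Let $M(\xi)$ be the matrix $M$ of $F_B^+$ at the center, in the frames given by $\xi$.

\begin{lemma}\label{expansion}
If $B$ is self-dual, then
$$
E\big(B\#(\xi,\lambda)\big)=2+2\lambda^2M_{00}(\xi)+O(\lambda^3/\rho^3).
$$
The constant depends only on $g$ and on a bound for $\rho^2|F_B|+\rho^3|\nabla_BF_B|$ on $\{r\le\rho\}$.
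\end{lemma}

\begin{proof}
Rescale so that $\rho=1$, and let $\alpha=\chi_1\varphi_\lambda\sigma$. In the radial gauge $|B|\le Cr$. Up to a bounded term supported in $\{r\le\lambda^2\}$, the self-dual curvature of the new connection is $F_B+\Psi$, where
$$
\Psi=(F_\alpha+[B\wedge\alpha])^+=(d_B\alpha+\alpha\wedge\alpha)^+ .
$$
Since $\varphi_\lambda\sigma$ is anti-self-dual for the Euclidean metric, $|\Psi|\le C\varphi_\lambda$. Hence $\|\Psi\|^2_{L^2}\le C\lambda^4|\log\lambda|$. As $d_B^*F_B=0$ and $|\alpha|\le C/r$, the form $d_B\alpha$ is orthogonal to $F_B$. By \eqref{model},
$$
\int\ip{F_B}{\Psi}=\ip{F_B(0)}{\Omega^1}\int_{\R^4}\frac{\varphi_\lambda^2}{r^2}+O(\lambda^3)=2\pi^2\lambda^2M_{00}+O(\lambda^3).
$$
Therefore $E^+=1+\lambda^2M_{00}+O(\lambda^3)$, and $E=2E^+$.
\end{proof}

Let $\mathcal N_\rho=\{\xi:M_{00}(\xi)<0\}$, where $M$ is computed from $B_\rho$.

\begin{lemma}\label{join}
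Let $\rho$ be small and $\xi\in\mathcal N_\rho$. For all sufficiently small $\lambda$, the connection $B_\rho\#(\xi,\lambda)$ is joined in $\{E<2\}$ to a connection gauge equivalent to $\Theta$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} The set $\mathcal N_\rho$ is open and projects onto $\{F_{B_\rho}\ne0\}$, which is connected by Theorem \ref{nodal}. The fibers are connected, because the negative set of a nonzero traceless quadratic form is nonempty and connected in $\mathbb{RP}^3$. So $\mathcal N_\rho$ is path connected. By Lemma \ref{expansion}, it suffices to treat one datum.

We take the datum $\xi_0$ at $y$ given by the regular gauge. By Lemma \ref{inst}$(iii)$, $\rho^2M_{00}(\xi_0)\to-6$, and the constant in Lemma \ref{expansion} is uniform in $\rho$. Hence there is a small $\varepsilon>0$, independent of $\rho$, such that
$$
E\big(B_\rho\#(\xi_0,\lambda)\big)\le2-\lambda^2/\rho^2\qquad\mbox{for }0<\lambda\le\varepsilon\rho .
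$$
We may thus increase $\lambda$ to $\varepsilon\rho$.

\textbf{Step 2.} Consider the path $\big(I_\rho+t(B_\rho-I_\rho)\big)\#(\xi_0,\varepsilon\rho)$, $t\in[0,1]$. Gluing changes the energy by an integral over $\{r\le\rho\}$. By Lemma \ref{inst}$(ii)$ and $(iii)$, the energy along this path converges uniformly as $\rho\to0$, to a limit independent of $t$. So for small $\rho$ it stays below $2-\varepsilon^2/2$.

\textbf{Step 3.} At $t=0$ the connection is $h\sigma'$ on the product bundle, where
$$
h=\chi_{\sqrt\rho}\,\varphi_\rho+\chi_{\varepsilon^2\rho}(1-\varphi_\rho)-\chi_\rho\varphi_{\varepsilon\rho}.
$$
The derivative of $\varphi_\rho-\varphi_{\varepsilon\rho}$ has the sign of $\varepsilon\rho^2-r^2$. For small $\varepsilon$, the cut-offs do not reverse this sign. Thus $h$ increases from $0$ and then decreases to $0$. The Euclidean energy of $h\sigma'$ is a constant multiple of
$$
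\int_0^\infty\big(r^2h'^2+4h^2(1-h)^2\big)\frac{dr}r .
$$
For $s\ge1$ let $h_s(r)=\min\{h(r),h(sr)\}$. Its energy is that of $h$ with an interval omitted, and $\sup h_s\to0$ as $s\to\infty$. Once $\sup h_s\le\frac12$, shrinking $h_s$ linearly to zero decreases the energy further.

These connections are supported in $\{r\le\sqrt\rho\}$, where the Riemannian and Euclidean energies agree up to a factor $1+O(\rho)$. We obtain an $H^1$-continuous path to $\Theta$ in $\{E<2\}$. Since $E$ is continuous on $H^1$, it can be replaced by a polygonal path of smooth connections.
\end{proof}

\begin{proposition}\label{loop}
If $G$ fails to be admissible at some point $x_1\ne y$, then $(P)$ has a solution with $E<2$.
\end{proposition}

\begin{proof}
By Lemma \ref{inst}$(i)$, we may fix a small $\rho$ such that $F_{B_\rho}(x_1)$ is not admissible. Choose a datum at $x_1$ for which $L=\mathrm{diag}(s_1,s_2,s_3)$. Rotate its gauge by $q(t)=\cos t+e_1\sin t$, $0\le t\le\pi$. This gives a loop $\xi_t$ with
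$$
M_{00}(\xi_t)=\mu_1\cos^2t+\mu_2\sin^2t<0 .
$$
For small $\lambda$, the connections $A_t=B_\rho\#(\xi_t,\lambda)$ therefore have $E<2$. They form a closed loop over $X\setminus\{x_1\}$. Near $x_1$ they equal $\varphi_\lambda q\sigma\bar q$, and they are extended over $x_1$ by the periodic gauge transformations $qu^{-1}\bar q$.

We obtain a bundle over $S^1\times X$. Let $D$ be a small ball about $x_1$, and $X_0=X\setminus\operatorname{int}D$. Up to homotopy and inversion, the bundle is made from trivial bundles over $S^1\times D$ and $S^1\times X_0$ by the clutching map
$$
k(t,v)=q(t)\,v\,\bar q(t)\,v^{-1},\qquad v\in S^3 .
$$
Both pieces have zero cohomology in degrees at least $2$, so every map from them to $S^3$ is null-homotopic. If the bundle were trivial, $k$ would be null-homotopic. The maps $(t,v)\mapsto q(t)v\bar q(t)$ and $(t,v)\mapsto v$ would then be homotopic. However, the preimage of $1$ under each is $S^1\times\{1\}$, and the two framings differ by the generator of $\pi_1(SO(3))$. These framed circles are not framed cobordant in the spin manifold $S^1\times S^3$; this is Pontryagin's description of the generator of $\pi_4(S^3)$.

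Thus, after trivializing over $[0,\pi]\times X$, we have $A_\pi=\gamma^*A_0$ with $\gamma$ not null-homotopic. By Lemma \ref{join}, we can choose the trivialization so that a path in $\{E<2\}$ joins $\Theta$ to $A_0$. Follow this path, then $A_t$, and then the image of the first path under $\gamma$, in reverse. Proposition \ref{pass} applies.
\end{proof}

\section{A nondegeneracy result for self-dual forms}

\begin{theorem}\label{lewy}
Let $\Phi$ be a closed self-dual $\im\HH$-valued form on a connected oriented Riemannian four-manifold. Assume that $\Phi$ is everywhere admissible and that $\kappa\not\equiv0$. Then the zeros of $\Phi$ are isolated, and $\det L>0$ away from them. On a small sphere about each zero, $L$ is homotopic in $GL^+(3,\R)$ to $x\mapsto R(\bar x/|x|)$.
\end{theorem}

Zeros can occur. An example on $\HH$ is $L=\mathrm{diag}(2,-1,-1)R(\bar x)$.

We begin on the open set where $\mu_1<\mu_2$ and $\mu_3<\mu_4$. There $\kappa=-\mu_1-\mu_4$ is smooth. Choose locally a smooth orthonormal basis $(q_l)$ in which $q_1$ and $q_4$ are eigenvectors for $\mu_1$ and $\mu_4$. Put $\vartheta_{lk}=\sum_i\ip{\nabla_iq_k}{q_l}e_i$. For $k,l\in\{2,3\}$ define
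$$
\tau_{1k}=q_1\vartheta_{k1},\qquad \tau_{4k}=q_4\vartheta_{k4},\qquad
Y_{lk}=\bar q_l\tau_{1k},\qquad K_{lk}=\ip{Mq_k}{q_l}.
$$
The following two vector fields and the function $\mathfrak e$ do not depend on the choices:
$$
Y=Y_{22}+Y_{33},\quad W=\sum_{k,l}K_{lk}Y_{lk},\quad
\mathfrak e=1+(|\nabla q_1|+|\nabla q_4|)\Big(\sum_k|\tau_{1k}-\tau_{4k}|^2\Big)^{1/2}.
$$

\begin{lemma}\label{ineq}
Let $\Phi$ be closed, self-dual and admissible. At a point of the above set, take $q_2,q_3$ to be eigenvectors for $\mu_2,\mu_3$. Then
$$
\dv Y=-|Y|^2+O(\mathfrak e),\qquad
\Delta\kappa\le4\dv W-2\kappa|Y_{22}-Y_{33}|^2+C\mathfrak e\kappa ,
$$
with constants depending only on a local bound for the curvature.
\end{lemma}

\begin{proof}
We may arrange that $\vartheta_{23}=0$ at the point. Let $\{k,k'\}=\{2,3\}$, and differentiate $Y_{kk}=\bar q_kq_1\vartheta_{k1}$. Left multiplication by $\bar q_kq_1$ is skew, so the second derivatives of $q_1$ contribute only curvature. We find
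$$
\dv Y_{kk}=\ip{\bar q_4q_1\vartheta_{k1}}{\vartheta_{4k}}
+\ip{\bar q_kq_{k'}\vartheta_{k1}}{\vartheta_{k'1}}
+\ip{\bar q_kq_4\vartheta_{k1}}{\vartheta_{41}}
+\ip{\bar q_kq_1\vartheta_{41}}{\vartheta_{4k}}+O(1).
$$
Substitute $\vartheta_{k1}=\bar q_1\tau_{1k}$ and $\vartheta_{4k}=-\bar q_4\tau_{4k}$. For mutually orthogonal quaternions $a,b,c$, the product $\bar ab\bar c$ is alternating. Therefore the first term is $-\ip{\tau_{1k}}{\tau_{4k}}$ and the second is $-\ip{Y_{kk}}{Y_{k'k'}}$. The last two add up to $\ip{\bar q_kq_4\bar q_1(\tau_{1k}-\tau_{4k})}{\vartheta_{41}}$. Hence
\begin{equation}\label{divY}
\dv Y_{kk}=-\ip{Y_{kk}}{Y}+O(\mathfrak e),
\end{equation}
which gives the first assertion.

For $l\in\{1,4\}$, differentiating $Mq_l=\mu_lq_l$ gives $v_{lk}=(\mu_l-\mu_k)\tau_{lk}$. The second order perturbation formula for the simple eigenvalues $\mu_1,\mu_4$ yields
$$
\Delta\kappa=\sum_{k=2,3}\ip{(\Delta M)q_k}{q_k}-2\sum_{k=2,3}\,\sum_{l=1,4}(\mu_l-\mu_k)|\tau_{lk}|^2 .
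$$
By \eqref{entries} and Lemma \ref{closed}, in frames diagonalizing $L$ the first sum equals $2(\mathcal RL)_{33}=\mathcal R_{33}\kappa$. Next use $|\tau_{4k}|^2\ge2\ip{\tau_{4k}}{\tau_{1k}}-|\tau_{1k}|^2$ and $v_{1k}+v_{4k}=-v_{2k}-v_{3k}$. This gives
$$
-2\sum_{l=1,4}(\mu_l-\mu_k)|\tau_{lk}|^2\le4\ip{v_{2k}+v_{3k}}{\tau_{1k}}-(2\kappa+4\mu_k)|Y_{kk}|^2 .
$$
For $k,l\in\{2,3\}$ we have $v_{lk}=q_l\nabla K_{lk}$ at the point, so
$$
\sum_k\ip{v_{2k}+v_{3k}}{\tau_{1k}}=\sum_{k,l}\ip{\nabla K_{lk}}{Y_{lk}}=\dv W-\sum_k\mu_k\dv Y_{kk}.
$$
Inserting \eqref{divY}, and using $0\le\mu_k\le\kappa$, we obtain the second assertion.
\end{proof}

\begin{corollary}\label{positive}
Under the hypotheses of Theorem \ref{lewy}, $\kappa>0$ wherever $\Phi\ne0$.
\end{corollary}

\begin{proof}
Lemma \ref{ineq} applies near any point where $\Phi\ne0$ and $\kappa=0$. Since $0\le K\le\kappa$, we have $|W|\le C\kappa$ there. Thus $\Delta\kappa\le\dv(\kappa V)+C\kappa$ for a bounded field $V$. The weak Harnack inequality \cite[Theorem 8.18]{GT} forces $\kappa=0$ near that point. The claim follows because $\{\Phi\ne0\}$ is connected.
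\end{proof}

The next two lemmas treat the leading Taylor polynomial of $\Phi$ at a zero.

\begin{lemma}\label{poly}
Let $\Phi$ satisfy the hypotheses of Theorem \ref{lewy} on Euclidean $\HH$. Suppose that its coefficients are homogeneous polynomials of degree $m\ge1$. Then $\kappa>0$ on $\HH\setminus\{0\}$, and $a\bar x\in\ker M(x)$ for a constant quaternion $a\ne0$.
\end{lemma}

\begin{proof}
The zero set $Z_0$ of $\Phi$ is algebraic of dimension at most $2$. It is therefore polar, and removable for continuous superharmonic functions.

\textbf{Step 1.} Let $k\in\{2,3\}$, and suppose that $\mu_1<\dots<\mu_k$ at $x_0$. Let $\psi\le\mu_k$ be smooth near $x_0$, with equality at $x_0$. In an eigenbasis at $x_0$, put $d_l=\mu_l-\mu_k$ and $v_l=v_{lk}$. Let $\tau_l=v_l/d_l$ for $l<k$, and let $\tau_l\in\HH$ be arbitrary for $l>k$. We claim that, at $x_0$,
\begin{equation}\label{touch}
|v_k|=|\nabla\psi|,\qquad \Delta\psi\le\sum_{l\ne k}\big(2d_l|\tau_l|^2-4\ip{v_l}{\tau_l}\big).
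\end{equation}
The first $k-1$ eigenvectors are smooth near $x_0$. Projecting an affine field onto their orthogonal complement, we obtain a field $w$ orthogonal to them with
$$
w(x_0)=q_k,\qquad \partial_iw(x_0)=-\sum_{l\ne k}\ip{\bar q_l\tau_l}{e_i}q_l .
$$
The function $\ip{(M-\psi)w}{w}$ is nonnegative and vanishes at $x_0$. Its gradient and Laplacian there give \eqref{touch}, since $\Delta M=0$.

\textbf{Step 2.} We show that $\mu_2\equiv0$. Off $Z_0$, take $k=2$ and $\tau_3=\tau_4=\tau_1$. Since $\sum d_l=-4\mu_2$ and $\sum v_l=0$,
\begin{equation}\label{mutwo}
\Delta\psi\le4|\nabla\psi||\tau_1|-8\mu_2|\tau_1|^2 .
\end{equation}
Here $\tau_1$ is locally bounded. By the strong maximum principle for viscosity supersolutions, either $\mu_2\equiv0$ or $\mu_2>0$ on the connected set $\HH\setminus Z_0$. In the second case \eqref{mutwo} gives $\Delta\psi\le|\nabla\psi|^2/(2\psi)$. Then $\sqrt{\mu_2}$ is superharmonic off $Z_0$, hence on $\HH$. This is impossible, since it attains its minimum at $0$.

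\textbf{Step 3.} By Corollary \ref{positive}, $\mu_3>0$ off $Z_0$. Take $k=2$ and $\psi=0$ in \eqref{touch}. The right side is nonnegative and strictly convex in $(\tau_3,\tau_4)$, and it vanishes at $(\tau_1,\tau_1)$. Hence $v_l=d_l\tau_1$ for every $l$.

Let $p$ be a nonzero column of the adjugate of $M$, divided by the greatest common divisor of its entries. It is a homogeneous polynomial field with $Mp=0$. Differentiating this identity and using $v_l=d_l\tau_1$, we find, on a dense open set,
\begin{equation}\label{twistor}
\partial_ip=a\bar e_i+t_ip\qquad(i=0,\dots,3)
\end{equation}
for some $a(x)\in\HH$ and $t_i(x)\in\R$.

After complexification, the linear map $(a,t)\mapsto(a\bar e_i+t_ip)_i$ is injective wherever $p\ne0$. Indeed, a nonzero right ideal of $\HH\otimes\mathbb C\cong M_2(\mathbb C)$ has dimension at least $2$. So $(a,t)$ is a rational function on $\mathbb C^4$, regular off $\{p=0\}$. That set has codimension at least $2$, and therefore $(a,t)$ is polynomial. But $t$ is homogeneous of degree $-1$, so $t=0$.

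Equality of mixed derivatives in \eqref{twistor} now gives $\partial_ja=(\partial_0a)\bar e_j$, and then $(\partial_0a)[e_1,e_2]=0$. Thus $a$ is constant. By homogeneity, either $p$ is constant or $p=a\bar x$ with $a\ne0$.

\textbf{Step 4.} Let $n=p/|p|$. Off $Z_0$, apply \eqref{touch} with $k=3$ and $\tau_4=\tau_1$. Now $d_1+d_4=-3\mu_3$, $d_2=-\mu_3$ and $|v_2|\le\mu_3|\nabla n|$. Hence
$$
\Delta\psi\le\frac{2|v_2|^2}{\mu_3}+4\ip{v_2+v_3}{\tau_1}-6\mu_3|\tau_1|^2
\le\frac{2|v_2|^2}{\mu_3}+\frac{2|v_2+v_3|^2}{3\mu_3}
\le\frac{3|\nabla\psi|^2}{4\psi}+8|\nabla n|^2\psi .
$$
So $\phi=\mu_3^{1/4}$ satisfies $\Delta\phi\le2|\nabla n|^2\phi$ off $Z_0$. Since $Z_0$ is polar, the inequality holds on all of the connected set $\{p\ne0\}$. The strong maximum principle gives $\phi>0$ there. As $\phi(0)=0$, the field $p$ is not constant, and the lemma follows.
\end{proof}

\begin{lemma}\label{leading}
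Under the hypotheses of Theorem \ref{lewy}, let $\Phi_0$ be the leading Taylor polynomial of $\Phi$ at a zero. Then $\kappa(\Phi_0)\not\equiv0$.
\end{lemma}

\begin{proof}
Use normal coordinates and a radially parallel frame. By Theorem \ref{nodal}, $\Phi=\Phi_0+O(r^{m+1})$, where $\Phi_0\not\equiv0$ is homogeneous of degree $m\ge1$. It is closed, self-dual and admissible for the Euclidean metric. Suppose that $\kappa(\Phi_0)\equiv0$. Then
\begin{equation}\label{decay}
\kappa=\kappa(\Phi)\le Cr^{m+1}.
\end{equation}

\textbf{Step 1.} The zeros of $\Phi_0$ on $S^3$ form an algebraic set of dimension at most $1$, which has zero capacity. Given $\delta>0$, choose $\zeta_0\in C^\infty(S^3)$ vanishing near this set, with $\int\zeta_0^2=1$ and $\int|\nabla\zeta_0|^2<\delta^2$. We work in the cone over its support, for $0<r\le r_0$ with $r_0$ small. There Lemma \ref{ineq} applies, and $\kappa>0$ by Corollary \ref{positive}.

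For $\Phi_0$ we have $K\equiv0$ and $\mu_4=-\mu_1$. Lemma \ref{closed} then gives $v_{1k}+v_{4k}=0$, that is, $\tau_{1k}=\tau_{4k}$. The rescalings of $\Phi$ converge smoothly to $\Phi_0$, so $\mathfrak e=o(r^{-2})$ in the cone.

Put $\ell=\log\kappa$ and $N=2Y-4W/\kappa$. In an eigenbasis,
$$
N=2\,\frac{\mu_3-\mu_2}{\kappa}\,(Y_{22}-Y_{33}),
$$
so $|N|\le2|Y_{22}-Y_{33}|$ by admissibility. Lemma \ref{ineq} gives
$$
\dv\big(\kappa(\nabla\ell+N-2Y)\big)\le-\tfrac12\kappa|N|^2+C\mathfrak e\kappa .
$$
Set $V_1=\nabla\ell-2Y$ and $V_2=\nabla\ell+N$. Dividing by $\kappa$ and using the formula for $\dv Y$, we obtain
\begin{equation}\label{riccati}
\dv Y\le-|Y|^2+o(r^{-2}),\qquad \dv V_2\le-\tfrac12|V_1|^2-\tfrac12|V_2|^2+o(r^{-2}).
\end{equation}

\textbf{Step 2.} Let $\zeta=r^{-1}\zeta_0(x/r)\zeta_T(\log r)$. Here $\zeta_T=1$ on $[-T,\log r_0-1]$, with fixed monotone transitions to $0$ of unit length at both ends. Write
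$$
(V,V')_T=\frac1T\int\zeta^2\ip{V}{V'},\qquad \nu=\frac{\nabla r}{r}.
$$
As $T\to\infty$ we have $\|\nu\|_T\to1$, and eventually $T^{-1}\int|\nabla\zeta+\zeta\nu|^2\le\delta^2$. Multiplying \eqref{riccati} by $\zeta^2$ and integrating by parts gives
\begin{align*}
\|Y\|_T^2&\le-2(\nu,Y)_T+2\delta\|Y\|_T+o(1),\\
\tfrac12\|V_1\|_T^2+\tfrac12\|V_2\|_T^2&\le-2(\nu,V_2)_T+2\delta\|V_2\|_T+o(1).
\end{align*}
These norms are therefore bounded, and completing squares yields
\begin{equation}\label{means}
2(\nu,Y)_T\le\delta^2+o(1),\quad \|V_1\|_T\le2+2\delta+o(1),\quad (\nu,V_2)_T\le\delta^2+o(1).
\end{equation}

Since $\|\nabla\ell\|_T$ is bounded, using the Euclidean volume form changes $(\nu,\nabla\ell)_T$ by only $o(1)$. Integrating by parts in $t=\log r$ and applying \eqref{decay} at the inner end, we get
\begin{equation}\label{lower}
(\nu,\nabla\ell)_T=-\frac1T\int_\R\int_{S^3}\zeta_0^2\,(\zeta_T^2)'\,\ell+o(1)\ge m+1-o(1).
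\end{equation}
As $\nabla\ell=V_1+2Y$, it follows that $m+1\le2+2\delta+\delta^2$. Since $\delta$ is arbitrary, $m=1$.

\textbf{Step 3.} The matrix $M^0$ of $\Phi_0$ is now linear in $x$, and has rank at most $2$. Fix $x$ with $M^0(x)\ne0$, an eigenbasis at $x$, and $k\in\{2,3\}$. For every vector $h$, the principal minor of $M^0(x+th)$ on $q_1,q_4,q_k$ vanishes. Its coefficients of $t$ and $t^2$ give $M^0_{kk}(h)=0$ and $M^0_{1k}(h)^2=M^0_{4k}(h)^2$. Thus $M^0_{4k}=\pm M^0_{1k}$ as linear forms.

The relation $v_{1k}+v_{4k}=0$ becomes $(q_1\pm q_4)\nabla M^0_{1k}=0$, so $\tau_{1k}=0$ for $\Phi_0$. Consequently $N=o(r^{-1})$ for $\Phi$. By \eqref{means}, $(\nu,\nabla\ell)_T\le\delta^2+o(1)$, which contradicts \eqref{lower} for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lewy}]
By Corollary \ref{positive}, $\det L>0$ away from the zeros. At a zero, Lemmas \ref{leading} and \ref{poly} show that the leading polynomial $L_0$ is invertible on $S^3$. So the zero is isolated, and $L$ is homotopic to $L_0$ on small spheres. By polar decomposition, $L_0$ is homotopic to $R(q_1)$, where $q_1:S^3\to S^3$ is a lowest eigenvector field. This field is everywhere orthogonal to the kernel vector $a\bar x$. It is therefore homotopic to $a\bar x/|a|$, and hence to $\bar x$.
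\end{proof}

\section{Proof of Theorem \ref{main}}

Let $X$ be a smooth integral homology four-sphere. Suppose that, for some metric, $(P)$ has no solution with $E<2$. We prove that $X$ is diffeomorphic to $S^4$.

By Proposition \ref{loop}, the form $G$ is admissible on $X\setminus\{y\}$. By \eqref{model} and Lemma \ref{green}, its matrix near $y$ is
$$
L=2r^{-4}\big(R(\bar x/r)+O(r^2)\big).
$$
So Theorem \ref{lewy} applies, and the zero set $Z$ of $G$ is finite. The three components of $G$ trivialize $\Lambda^+$ away from $Z\cup\{y\}$. Around each of these points, the trivialization differs from a smooth one by the same homotopy class, that of $R(\bar x/r)$. This class generates $\pi_3(SO(3))$, and contributes $\pm4$ to the first Pontryagin number. Hence
$$
|p_1(\Lambda^+)|=4(1+\#Z).
$$
On the other hand, $p_1(\Lambda^+)$ is twice the Euler number of $X$ plus three times its signature, and so equals $4$. Thus $Z=\emptyset$.

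The first component of $G$ is now a closed self-dual form without zeros, so it is symplectic on $X\setminus\{y\}$. Replace $G$ by $G-d(\chi_\varepsilon\beta)$. On $\{r\le\varepsilon\}$ this differs from $G_0$ by $O(r^{-2})$, whereas each component of $G_0$ is nondegenerate of size $r^{-4}$. For small $\varepsilon$, the first component therefore remains symplectic. Near $y$ it equals the first component of $dz\wedge d\bar z$, a constant symplectic form in the coordinate $z=x^{-1}$.

Since $H_2(X\setminus\{y\};\mathbb Z)=0$, Theorem \ref{gromov} gives a diffeomorphism $X\setminus\{y\}\to\HH$ which equals $x\mapsto x^{-1}$ near $y$. It extends to a diffeomorphism from $X$ onto $\HH\cup\{\infty\}=S^4$.

Therefore, if $X$ is not diffeomorphic to $S^4$, problem $(P)$ has a solution with $0<E<2$ for every metric. As observed in the introduction, this solution is irreducible. \qed

\end{document}
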